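\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{microtype,mathrsfs,amssymb,mathtools}
\usepackage[colorlinks,citecolor=black,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Stab}{\operatorname{Stab}}

\title[Cubulating free-product-by-cyclic groups]{Cubulating free-product-by-cyclic groups with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

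\begin{document}

\begin{abstract}
Let $G$ be a finitely generated free product of residually finite groups or, more generally, a group hyperbolic relative to residually finite subgroups. We show that a mapping torus of $G$ that is hyperbolic relative to the suspensions of such a peripheral structure acts relatively geometrically on a CAT(0) cube complex. The automorphism need not be irreducible or atoroidal. In particular, every free-by-cyclic group is cubulated relative to its maximal polynomially growing suspensions. We also show that it is virtually compact special if and only if these suspensions are, which proves a conjecture of Hagen and Wise.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\phi$ be an automorphism of a free group $F$ of finite rank. When the mapping torus $F\rtimes_\phi\Z$ is hyperbolic, a theorem of Hagen and Wise \cite{HW16,HW15} states that it is cubulated. This fails for general $\phi$ \cite{Ger}. However, the mapping torus is always hyperbolic relative to the suspensions of the maximal polynomially growing subgroups \cite{GL,Gho23,DL}, and the same holds if $F$ is replaced by a torsion-free hyperbolic group \cite{DK2}. One can therefore look for a cubulation relative to these suspensions.

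The main theorem of Dahmani and Krishna \cite{DK} provides a relative cubulation for an automorphism of a torsion-free group $H_1*\dots*H_k*F_r$, with $k+r\geq3$, that is fully irreducible and atoroidal relative to the $H_i$. They asked whether atoroidality can be dropped, and whether every mapping torus of a torsion-free hyperbolic group is relatively cubulated \cite[\S1.3]{DK}. With Mutanguha, they went on to treat the mapping tori of hyperbolic groups that are themselves hyperbolic \cite{DKM}. More recently, Dahmani, Hughes, Kudlinska and Touikan \cite{DHKT} used this to produce virtually special Dehn fillings of free-by-cyclic groups. In this article we answer both questions for residually finite groups, with no assumption on the dynamics of the automorphism.

\subsection{Main result}

Let $\Gamma=G\rtimes_\phi\langle t\rangle$, and let $A\leq G$ have $\phi$-periodic conjugacy class. A \emph{suspension} of $A$ is a subgroup $\langle A,t^ng\rangle$, where $g\in G$, the element $t^ng$ normalises $A$, and $n>0$ is minimal. Following Einstein and Groves \cite{EG20}, an action of a relatively hyperbolic group $(\Gamma,\scrP)$ on a CAT(0) cube complex is \emph{relatively geometric} if it is cocompact, each member of $\scrP$ fixes a point, and each cube stabiliser is finite or conjugate to a finite index subgroup of a member of $\scrP$. The pair $(\Gamma,\scrP)$ is then \emph{relatively cubulated}.

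\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group, hyperbolic relative to a finite family $\calA$ of infinite residually finite subgroups, and let $\phi$ be an automorphism permuting their conjugacy classes. Assume that $\Gamma=G\rtimes_\phi\Z$ is hyperbolic relative to their suspensions, one for each $\phi$-orbit. Then $\Gamma$ is relatively cubulated for this peripheral structure.
\end{theorem}

The assumption on $\Gamma$ is needed for the conclusion to make sense. The two principal cases are the following.

\begin{cor}\label{cor:main}
Let $\phi$ be any automorphism of $G$, and let $\Gamma=G\rtimes_\phi\Z$.
\begin{enumerate}
\item Let $G=H_1*\dots*H_k*F_r$ be finitely generated, with each $H_i$ residually finite. Then $\Gamma$ is relatively cubulated for every relatively hyperbolic structure that consists of suspensions of infinite finitely generated subgroups and in which the infinite $H_i$ are parabolic.
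\item Let $G$ be a residually finite torsion-free hyperbolic group, for instance a free group of finite rank. Then $\Gamma$ is relatively cubulated for the suspensions of the maximal polynomially growing subgroups.
\end{enumerate}
\end{cor}

For residually finite factors, (1) removes full irreducibility, atoroidality, torsion-freeness and the bound on $k+r$ from the theorem of \cite{DK}. It applies in particular to the polynomial growth structure of \cite{DL}.

Relative cubulation also leads to proper actions. We call a group \emph{virtually special} if it has a finite index subgroup that is the fundamental group of a \emph{compact} special cube complex.

\begin{theorem}\label{thm:special}
In Theorem~\ref{thm:main}, $\Gamma$ is virtually special if and only if all the suspensions are. In particular, if $F\rtimes_\phi\Z$ is hyperbolic relative to virtually abelian subgroups, then it is virtually special, and it acts freely on a locally finite, finite-dimensional CAT(0) cube complex.
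\end{theorem}

The last assertion was conjectured in the introduction of \cite{HW16}. Both theorems rest on general statements about relatively hyperbolic groups. The first is a converse to the Dehn filling results of \cite{GM23,EG22}.

\begin{theorem}\label{thm:lift}
For every relatively hyperbolic group $(\Gamma,\scrP)$ there is a finite set $B\subset\Gamma\setminus\{1\}$ with the following property. If there are finite index normal subgroups $N_P\lhd P$, for $P\in\scrP$, that avoid $B$ and such that $\Gamma/\langle\!\langle N_P:P\in\scrP\rangle\!\rangle$ is cubulated, then $(\Gamma,\scrP)$ is relatively cubulated.
\end{theorem}

\begin{theorem}\label{thm:upgrade}
If $(\Gamma,\scrP)$ is relatively cubulated and every $P\in\scrP$ is virtually special, then $\Gamma$ is virtually special.
\end{theorem}

\subsection{Method}

Killing deep characteristic subgroups of the members of $\calA$ turns $\Gamma$ into a hyperbolic mapping torus of a hyperbolic group. Such fillings appear in \cite{DHKT}. The difficulty is to bring walls back from the quotient, since the quasiconvexity constants of its hyperplanes depend on the filling. We replace hyperplanes by walls that separate two prescribed closed subsets of the boundary. The convex hull of such a wall is in a known position, and the components of its preimage are uniformly quasiconvex. This gives Theorem~\ref{thm:lift} in Section~\ref{sec:lift}. Fillings with virtually free peripheral quotients give Theorem~\ref{thm:upgrade} in Section~\ref{sec:upgrade}.

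At this point Theorem~\ref{thm:main} would follow by quoting \cite{DKM}, which relies on \cite{DK}. We give an independent proof of the required hyperbolic case, for the following reason.

\begin{remark}
In the construction of \cite[\S4.1]{DK}, which follows \cite{HW16}, a primary bust $d$ is disjoint from all secondary busts. The two nuclei adjacent to $d$ therefore flow into the same complementary component of the primary busts. For large tunnel length, other nuclei appear to join the two levels concerned. Both slopes of $d$ would then lie in one immersed wall, contrary to the ladder overlap property. We have not been able to resolve this point, and nothing below depends on those walls. A reader who takes the main theorem of \cite{DKM} as given may skip Sections~\ref{sec:flow} and~\ref{sec:tilings}.
\end{remark}

Our walls in a hyperbolic group $F\rtimes\Z$ are assembled from finite partitions of $\partial F$. They are analogues of the surfaces transverse to a suspension flow studied by Cooper, Long and Reid \cite{CLR}. As in their work, quasiconvexity comes from making every leaf spiral. We construct pieces that trap leaves and glue these pieces at random. A given leaf escapes with exponentially small probability, while there are only polynomially many leaf segments, so the Lov\'asz local lemma gives a finite gluing that traps them all. The idea of closing up a random tree of pieces is borrowed from Bowen \cite{Bow}.

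The results on mapping tori are deduced in Section~\ref{sec:torus}.

\subsection{Questions}

We have not removed residual finiteness. Thus Theorem~\ref{thm:main} does not recover the statement of \cite{DK} for factors that are not residually finite.

\begin{question}
Does Theorem~\ref{thm:main} hold for arbitrary peripheral subgroups, for instance when $G$ is a free product of three infinite simple groups with property (T)?
\end{question}

Theorem~\ref{thm:special} reduces the virtual specialness of free-by-cyclic groups to the following.

\begin{question}
For which polynomially growing $\phi$ is $F\rtimes_\phi\Z$ virtually special?
\end{question}

\section{Cubulations and Dehn fillings}

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Relatively hyperbolic groups are finitely generated, and their peripheral subgroups are infinite, except possibly after a filling.

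\subsection{Hyperbolic groups}
We use the following results about a hyperbolic group $\Lambda$.
\begin{enumerate}
\item[(H1)] $\Lambda$ is cubulated if and only if it is virtually special \cite{Ago}, \cite[Lemma 7.14]{Wis}. In that case, every product of two quasiconvex subgroups is separable \cite{HaW,Min06}. In particular, $\Lambda$ is residually finite and virtually torsion-free.
\item[(H2)] If $\Lambda$ acts cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilisers, then it is virtually special \cite[Theorem D]{GM23}.
\item[(H3)] If $\Lambda$ is cubulated and hyperbolic relative to $P_1,\dots,P_m$, then there are finite index subgroups $\dot P_i\leq P_i$ such that $\Lambda/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$ is hyperbolic and cubulated for all finite index $N_i\lhd P_i$ contained in $\dot P_i$ \cite{Wis,AGM16}.
\end{enumerate}

\subsection{Fillings}
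Let $X$ be the cusped space of $(\Gamma,\scrP)$ \cite{GM08}. It is a locally finite hyperbolic graph, obtained from a Cayley graph by attaching a combinatorial horoball to each peripheral coset. The \emph{depth} of a vertex is its distance to $\Gamma$. The vertices of depth at least $D$ over one coset span a \emph{$D$-horoball}. The group $\Gamma$ acts freely on vertices, with finitely many orbits at each depth. An infinite subgroup with no loxodromic element is parabolic.

A \emph{filling} is a quotient $\bar\Gamma=\Gamma/K$, where $K$ is normally generated by subgroups $N_P\lhd P$. A statement holds for \emph{long} fillings if it holds whenever the $N_P$ avoid a certain finite subset of $\Gamma\setminus\{1\}$. Up to loops and multiple edges, $\bar X=K\backslash X$ is then the cusped space of $\bar\Gamma$.
\begin{enumerate}
\item[(F1)] For long fillings, the groups $P/N_P$ embed in $\bar\Gamma$, and $\bar\Gamma$ is hyperbolic relative to them. It is hyperbolic if they are \cite{Osi,GM08}.
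\item[(F2)] There is $\delta$ such that $X$ and $\bar X$ are $\delta$-hyperbolic for long fillings, and their $D$-horoballs are convex for $D>\delta$. Given $R$, for long fillings the map $X\to\bar X$ is isometric on $R$-balls centred at depth at most $R$ \cite{GM08,AGM09}, \cite[\S2]{GMS}.
\item[(F3)] Suppose that $\Gamma$ acts relatively geometrically on $C$. There are finite index subgroups $P_C\leq P$ such that $K\backslash C$ is a CAT(0) cube complex for long fillings with $N_P\leq P_C$ \cite[\S6]{GM23}, \cite{EG22}.
\end{enumerate}

\subsection{Walls}
A \emph{wall} in a connected graph $Y$ is a nonconstant function $u\colon Y^0\to\Z/2$, considered up to adding a constant. We write $\partial u$ for the union of the edges on which $u$ is not constant. A \emph{carrier} of $u$ is a connected subgraph containing $\partial u$. Two walls \emph{cross} if together they take all four pairs of values.

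Crossing walls have intersecting carriers. Indeed, if the carriers are disjoint, then each lies on one side of the other wall. A shortest path to the union of the carriers shows that every vertex lies on one of these two sides.

Let $\Gamma$ act on $Y$ and preserve a family of walls such that each edge lies in finitely many $\partial u$. Then $\Gamma$ acts on Sageev's dual cube complex \cite{Sag95,HrW}. There is an equivariant map from $Y^0$ to its vertices, and the distance between two images is the number of separating walls. The action is cocompact if there are finitely many orbits of finite families of pairwise crossing walls.

We say that $u$ \emph{cuts} $g\in\Gamma$ if, for some vertex $y$, the sequence $u(g^ny)$ has different limits as $n\to\pm\infty$. The walls $g^nu$ are then distinct, and $g$ has unbounded orbits in the dual complex.

Suppose that $\Gamma$ is hyperbolic and acts properly and cocompactly on $Y$. A wall is \emph{quasiconvex} if it is preserved by a quasiconvex subgroup acting cocompactly on $\partial u$. Finitely many orbits of such walls give a cocompact dual complex \cite{Sag97}.

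We need two standard facts about a $\delta$-hyperbolic graph. The first is the \emph{coarse Helly property}: finitely many pairwise intersecting $\kappa$-quasiconvex sets all come within a distance depending only on $\delta,\kappa$ of one point. (Fix a basepoint, and project it to the set farthest from it.) The second is the following.

\begin{lemma}\label{lem:local}
For integers $\delta,\kappa$ there are $r_0,\kappa'$ with the following property. Let $Z$ be a subgraph of a $\delta$-hyperbolic graph, and let $r\geq r_0$. Suppose that every geodesic of length at most $r$ with endpoints in $Z$ lies in $\calN_\kappa(Z)$. Then the components of $\calN_\kappa(Z)$ are $\kappa'$-quasiconvex, and points of $Z$ in different components are more than $r$ apart. If $\partial u\subset Z$ and $Z_0$ is a component, then $\partial u\cap Z_0=\partial u_0$ for some function $u_0$.
\end{lemma}

\begin{proof}
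Points of $\calN_\kappa(Z)$ at distance $d\leq r-2\kappa$ are joined in $\calN_\kappa(Z)$ by a path of length at most $d+4\kappa$. Shortest paths in a component are thus local quasigeodesics, hence uniform quasigeodesics if $r_0$ is large. The second assertion is immediate. For the third, the cycles of the graph are generated by cycles of length bounded in terms of $\delta$. Each of these meets $\partial u$ in at most one component, so it contains an even number of edges of $\partial u\cap Z_0$.
\end{proof}

\section{The flow of a hyperbolic free-by-cyclic group}\label{sec:flow}

In this section and the next, $\Gamma=F\rtimes\langle t\rangle$ is hyperbolic, and $F$ is free on a finite set $S$ with $|S|\geq2$. Our aim is to cubulate $\Gamma$, so by (H1) we may replace $t$ by a power. By Brinkmann's theorem \cite{Bri}, we may then assume that
\[\max(|t^{-1}wt|,|twt^{-1}|)\geq3|w|\qquad\text{for all }w\in F.\]

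\subsection{Levels and expansion}

Let $\chi\colon\Gamma\to\Z$ kill $F$ and send $t$ to $1$. In the Cayley graph for $S\cup\{t\}$, the coset $t^nF$ spans a tree $T_n$, which we call \emph{level $n$}. Conjugation gives an action of $\Gamma$ on the Cantor set $E=\partial F$. We identify each $\partial T_n$ with $E$ so that left multiplication induces this action.

The letter $\eps$ always denotes a sign $\pm1$. The \emph{flow} $a\mapsto at^\eps$ is a uniform quasi-isometry $T_n\to T_{n+\eps}$ that induces the identity on $E$. Hence it preserves medians, convex hulls of subsets of $E$, and nearest point projections to these hulls, up to an error $C\geq1$.

Let $A,A'\subset E$ be disjoint closed sets with at least two points each. Write $b_n=b_n(A,A')$ for the distance between their hulls in $T_n$. If $b_n>0$, the shortest segment $[a,a']$ between the hulls is the \emph{bridge}. After enlarging the integer $C$, we have $|b_{n+\eps}-d(at^\eps,a't^\eps)|\leq C$. Put $K=10C$. Then
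\[b_n\geq K\quad\Longrightarrow\quad\max(b_{n-1},b_{n+1})\geq2b_n.\]
Call $(A,A')$ \emph{$\eps$-expanding} if $b_{\eps n}\to\infty$ as $n\to+\infty$. This property passes to subsets. If $b_{n+\eps}\geq K$ and $b_n<2b_{n+\eps}$, then the sequence at least doubles at every later step in the direction $\eps$. Therefore
\begin{equation}\label{eq:half}
b_{n+\eps}\leq\max(K,b_n/2)\ \text{ for all $n$, unless $(A,A')$ is $\eps$-expanding.}
\end{equation}

For an oriented segment $J$ in some level, let $J^-,J^+\subset E$ be the clopen sets of initial and terminal ends of lines through $J$. Call $J$ $\eps$-expanding if $(J^-,J^+)$ is, and \emph{short} if it has length $2K$. By \eqref{eq:half}, every short segment is expanding for at least one sign.

\begin{lemma}\label{lem:average}
\begin{enumerate}
\item If $(A,A')$ is $\eps$-expanding, there are levels $n$ with $\eps n$ arbitrarily large at which the bridge contains three disjoint $\eps$-expanding short segments.
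\item At some level, the axis of any given $g\in F\setminus\{1\}$ contains two consecutive short segments that are expanding with opposite signs.
\end{enumerate}
\end{lemma}

\begin{proof}
If a short segment $[a,a']$ is not $\eps$-expanding, then $d(at^\eps,a't^\eps)\leq K+C\leq\frac34d(a,a')$.

For (1), take $\eps n$ large with $b_{n+\eps}\geq b_n$. Cut the bridge into short segments and a remainder. If at most four of them were $\eps$-expanding, we would have $b_{n+\eps}\leq\frac34b_n+O(1)$, which is false.

For (2), take a level minimising the translation length of $g$, and cut the axis into short segments. By minimality, each sign occurs for some segment. As every segment has a sign, two consecutive ones have opposite signs.
\end{proof}

\subsection{Leaves}

The inclusion $F\to\Gamma$ extends continuously to an equivariant map $\theta\colon E\to\partial\Gamma$ \cite{Mit}. A \emph{leaf} is a pair $\lambda=(y,x)$ of distinct points with $\theta(y)=\theta(x)$. It determines an oriented line $\lambda_n$ in each $T_n$. The leaf has \emph{type $\eps$} if no pair of neighbourhoods of $y$ and $x$ is $\eps$-expanding. The leaves of type $\eps$ form a closed $\Gamma$-invariant set of lines, and they contain no $\eps$-expanding segment.

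Part (3) of the next lemma is known \cite{KL,Gho20}, and the retraction in the proof of (1) is Mitra's \cite{Mit}.

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item Every leaf has exactly one type, and leaves with a common endpoint have the same type.
\item Let $\lambda$ have type $\eps$, and let $\psi\colon\lambda_n\to\lambda_{n+\eps}$ send $a$ to the point nearest to $at^\eps$. Then $d(\psi a,\psi a')\leq\frac12d(a,a')+2K$.
\item The fibres of $\theta$ are finite.
\item The number of words of length at most $\ell$ read along leaves is bounded by a polynomial in $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a leaf has no type. Its endpoints then have closed neighbourhoods $A,A'$ that are expanding for both signs. Let $Y_A$ be the union of the hulls of $A$ in all levels. Levelwise projection is a coarsely Lipschitz retraction $\Gamma\to Y_A$, so $Y_A$ is quasiconvex, and so is $Y_{A'}$. These sets share a limit point. Hence infinitely many vertices of $Y_A$ lie at bounded distance from $Y_{A'}$, and so at distance at most some $M$ from the hull of $A'$ in their own level. But only finitely many levels have $b_n\leq M$, and each contains finitely many such vertices because $A\cap A'=\emptyset$. This is a contradiction. The remaining assertions hold because every ray contains an expanding short segment.

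(2) This follows from \eqref{eq:half}.

(3) Take $m$ points in a fibre. The leaves between them have one type $\eps$. The medians of two triples that share two points lie on a common leaf, and any two triples are related by at most three such moves. By (2), at level $\eps n$ with $n$ large, all medians lie in a ball of radius independent of $m$. This bounds $m$.

(4) Let $p(\ell)$ count these words for leaves of type $\eps$. The word $a^{-1}a'$ is determined by $(\psi a)^{-1}\psi a'$ and two words of length at most $C$. So $p(\ell)\leq Mp(\ell/2+2K)$ for a constant $M$.
\end{proof}

\begin{lemma}\label{lem:window}
For every $D$ there is $M$ with the following property. Let $\lambda$ be a leaf of type $\eps$, and let $e_0,\dots,e_\ell$ be edges of $\lambda$ at levels $n_i$ with $\eps n_i\leq\eps n_0$. Suppose that consecutive edges are at distance at most $D$ in $\Gamma$. Then every oriented line that agrees with $\lambda$ at level $n_0$ within distance $M(\ell+1)$ of $e_0$ runs through each $e_i$ at level $n_i$.
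\end{lemma}

\begin{proof}
Apply $\psi$ repeatedly to a vertex of $e_i$ until it reaches level $n_0$, and call the result $a_i$. After at most $D+2$ applications, the vertices coming from $e_i$ and $e_{i+1}$ are in one level, at bounded distance. They stay at bounded distance by Lemma~\ref{lem:leaves}(2). Thus $d(a_0,a_i)=O(\ell)$.

It remains to find $\rho$ such that agreement with $\lambda$ within distance $\rho$ of $\psi a$ implies agreement within distance $\rho$ of $a\in\lambda_n$. Let $m_n$ be the projection to $\lambda_n$ of an endpoint of the second line that is not an endpoint of $\lambda$. Then $d(\psi m_n,m_{n+\eps})\leq2C$. If $d(m_{n+\eps},\psi a)\geq\rho$, we get $d(m_n,a)\geq2(\rho-2C-2K)\geq\rho$ for large $\rho$. Moreover $m_n$ is on the corresponding side of $a$, since $\psi$ is a uniform quasi-isometry of lines fixing both ends.
\end{proof}

\subsection{Traps}

Let $h\in\Gamma$ with $\chi(h)\neq0$. Its \emph{sign} is that of $\chi(h)$. Let $\Phi^+$ and $\Phi^-$ be the $\theta$-preimages of its attracting and repelling fixed points. They are finite and $h$-invariant. As $k\to+\infty$, the iterates $h^{\pm k}$ push every compact subset of $E\setminus\Phi^\mp$ into any given neighbourhood of $\Phi^\pm$.

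\begin{lemma}\label{lem:fixed}
If $h$ has sign $\eps$, then leaves with endpoints in $\Phi^+$ have type $\eps$, and leaves with endpoints in $\Phi^-$ have type $-\eps$.
\end{lemma}

\begin{proof}
After taking a power, each point of the finite set $\Phi^+$ is fixed and attracting. Small neighbourhoods $A,A'$ of two of them satisfy $h^kA\subset A$ and $h^kA'\subset A'$ for large $k$. Then $b_{k\chi(h)}(A,A')=b_0(h^{-k}A,h^{-k}A')\leq b_0(A,A')$, so the pair is not $\eps$-expanding. For $\Phi^-$, consider $h^{-1}$.
\end{proof}

\begin{defn}
A \emph{trap} of sign $\eps$ is an element $h$ of sign $\eps$, together with a partition $E\setminus\Phi^+=U\sqcup V$ into nonempty open $h$-invariant sets. Its \emph{core} is the closed set $Z=U\cup\Phi^+\cup\Phi^-$.
\end{defn}

Backward iteration shows that $\Phi^-$ meets both $U$ and $V$.

\begin{lemma}\label{lem:trap}
If $(A,A')$ is $\eps$-expanding, there is a trap of sign $\eps$ with $A\subset U$ and $A'\subset V$.
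\end{lemma}

\begin{proof}
Orient bridges from $A'$ to $A$. Lemma~\ref{lem:average} gives disjoint $\eps$-expanding short segments $J',J_1,J''$, in this order, in a bridge. Applying it again, choose inductively an $\eps$-expanding short segment $J_{i+1}$ in a bridge of $(J_i^-,J_i^+)$, at a level further in the direction $\eps$. Then $J_i^\pm\subset J_{i+1}^\pm$. Two of these segments carry the same word, so $hJ_i=J_j$ for some $i<j$ and some $h$ of sign $\eps$. Write $J=J_i$. We have $A\subset J^+\subset hJ^+$ and $A'\subset J^-\subset hJ^-$.

The nonempty clopen set $E\setminus(J^-\cup J^+)$ is mapped into itself by $h$, so it contains a point $z\in\Phi^+$. This point is outside $J_1^-\cup J_1^+$. A line from $z$ to $A\cup A'$ thus contains $J'$ or $J''$. By Lemma~\ref{lem:fixed}, $\Phi^+$ misses $A\cup A'$.

Put $U=\bigcup_kh^kJ^+\setminus\Phi^+$. This set is open and invariant, contains $A$, and misses $A'$. The finite set $J^+\cap\Phi^-$ is $h$-invariant, so the clopen set $hJ^+\setminus J^+$ misses $\Phi^-$. Hence each point outside $\Phi^+$ has a neighbourhood that misses $h^{k+1}J^+\setminus h^kJ^+$ for all large $k$. It follows that $U$ is closed in $E\setminus\Phi^+$.
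\end{proof}

\begin{lemma}\label{lem:twotraps}
Let $J_1,J_2$ be consecutive short segments of an oriented line, expanding with opposite signs. There are two traps with opposite signs and disjoint cores such that $J_1^-\subset U_1$ and $J_2^+\subset U_2$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:trap} gives traps of signs $\eps_1=-\eps_2$ with the required inclusions, and with $J_1^+\subset V_1$ and $J_2^-\subset V_2$. Thus $V_1\cup V_2=E$. By symmetry, it remains to show that $\Phi_1^-$ misses $Z_2$.

Pick $y\in\Phi_1^-\cap U_1\subset V_2$. Then the fibres $\Phi_1^-$ and $\Phi_2^+$ are distinct, hence disjoint. If $\Phi_1^-$ meets $Z_2$, it meets $U_2$ or equals $\Phi_2^-$. In either case it contains some $x\in U_2$. The leaf $(y,x)$ has type $-\eps_1=\eps_2$. Its images under $h_2^{-k}$ accumulate on a leaf in $V_2\times U_2$ with endpoints in $\Phi_2^-$, which has type $-\eps_2$. This is impossible, since each type is closed.
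\end{proof}

\section{Walls from tilings of the boundary}\label{sec:tilings}

\subsection{Constructing walls}

A \emph{cylinder} is a set $a^+$, where $a$ is an oriented edge of $T_0$. Its \emph{label} is the label of $a$ in $S^{\pm1}$. Every clopen set is a finite disjoint union of cylinders.

\begin{defn}
A \emph{block} is a finite connected graph with all valences at least three, possibly with unpaired half-edges called \emph{ports}, and with the following data.
\begin{itemize}
\item Each half-edge $e$ carries a nonempty clopen set $A_e\subset E$. The sets at each vertex partition $E$, and ports carry cylinders.
\item Each edge $\{e,\bar e\}$ carries elements $\gamma_e=\gamma_{\bar e}^{-1}\in\Gamma$ with $A_e=\gamma_e(E\setminus A_{\bar e})$.
\end{itemize}
A \emph{tiling} is a block without ports.
\end{defn}

We identify a port with its oriented edge of $T_0$. Two ports with inverse labels can be glued into an edge, using the element of $F$ that carries one to the reverse of the other.

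Let $\Theta$ be the universal cover of a tiling. We \emph{develop} it by choosing positions $\gamma_v\in\Gamma$ for its vertices, so that $\gamma_{v'}=\gamma_v\gamma_e$ when $e$ leads from $v$ to $v'$. Put $A(e)=\gamma_vA_e$. Then $A(\bar e)=E\setminus A(e)$, and these sets decrease strictly along geodesics. So there is a continuous surjection $\pi\colon E\to\partial\Theta$ such that $x\in A(e)$ if and only if $e$ points towards $\pi(x)$.

Distinct oriented edges have distinct sets. Hence the fundamental group of the tiling embeds as a subgroup $H\leq\Gamma$. The maps $\pi$ and $v\mapsto\gamma_v$ are $H$-equivariant, and the latter is finite-to-one. The \emph{height} of $v$ is $\chi(\gamma_v)$. The height of an end is the limit of the heights along a ray, when this limit exists.

\begin{prop}\label{prop:wall}
If $\pi(x)=\pi(x')$ with $x\neq x'$, then this end has height $\pm\infty$. There is an $H$-invariant function $u\colon\Gamma\to\Z/2$, with $H$ cocompact on $\partial u$, that has the following property. If $\pi$ is constant near $x$, then for $f\in F$ near $x$, we have $u(f)=0$ if and only if $\pi(x)$ has height $+\infty$.
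\end{prop}

\begin{proof}
Fix a metric on $E$. The convergence property of the action of $F$ on $E$ gives:
\begin{enumerate}
\item[($*$)] Let $\eta,M>0$. For all but finitely many $\gamma$ with $|\chi(\gamma)|\leq M$, the image under $\gamma$ of the partition at any vertex of the tiling has a member whose complement has diameter less than $\eta$.
\end{enumerate}
Consider a ray towards $\pi(x)=\pi(x')$ with first edge $e$. At each later vertex, the complement of every member of the partition contains $\{x,x'\}$ or $A(\bar e)$. By ($*$), the heights leave every bounded set. They change by bounded steps, so they tend to $\pm\infty$.

Fix a triple $\tau$ of distinct points of $E$. Let $m(\gamma)$ be the median of $\pi(\gamma\tau)$. It is a vertex, unless two of the three ends coincide, in which case it is that end. Set $u(\gamma)=1$ if and only if the height of $m(\gamma)$ is at most $\chi(\gamma)$. This function is $H$-invariant. It has the last property stated, since two points of $f\tau$ are near $x$ when $f$ is.

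Suppose that $u(\gamma)\neq u(\gamma s)$ for a generator $s$. Some vertex $v$ of the geodesic from $m(\gamma)$ to $m(\gamma s)$ has height at bounded distance from $\chi(\gamma)$. No member of the partition at $v$ contains both two points of $\gamma\tau$ and two points of $\gamma s\tau$, as both medians would then lie in one direction at $v$. By ($*$), $\gamma^{-1}\gamma_v$ lies in a fixed finite set. So $H$ is cocompact on $\partial u$.
\end{proof}

Call a leaf $(y,x)$ \emph{persistent} if $\pi(y)\neq\pi(x)$ and $\pi$ is locally constant at neither endpoint.

\begin{lemma}\label{lem:qc}
If there is no persistent leaf, then $H$ is quasiconvex in $\Gamma$.
\end{lemma}

\begin{proof}
Let $E_0$ be the closed $H$-invariant set where $\pi$ is not locally constant. It meets every $A(e)$, because $A(e)$ is compact and has infinite image. By hypothesis, the compact sets $\theta(E_0\cap A(e))$ and $\theta(E_0\cap A(\bar e))$ are disjoint. There are finitely many orbits of edges. So there is $D$ such that every geodesic of $\Gamma$ between these two sets passes within $D$ of the positions of both endpoints of $e$.

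Given vertices $v\neq v'$ of $\Theta$, choose $y,x\in E_0$ so that the line from $\pi(y)$ to $\pi(x)$ contains $[v,v']$. One geodesic from $\theta(y)$ to $\theta(x)$ then passes within $D$ of $\gamma_w$ for all $w\in[v,v']$. Consecutive $\gamma_w$ are at bounded distance, so a geodesic from $\gamma_v$ to $\gamma_{v'}$ stays uniformly close to them.
\end{proof}

\subsection{Rings}

Consider a trap and a compact set $D\subset E\setminus Z$. Let $Q$ be the intersection of $V$ with a clopen neighbourhood of $\Phi^-$ that misses $D\cup\Phi^+$. Then $Q$ is clopen, and a large power $g$ of $h$ satisfies $Q\cup D\subset gQ$. The set $B=gQ\setminus Q$ contains $D$, and the sets $g^jB$, $j\in\Z$, partition $E\setminus Z$. As $\theta(B)$ is compact and avoids the fixed points of $g$, there is $N\geq3$ such that no leaf joins $B$ to $g^jB$ when $|j|\geq N$.

The associated \emph{ring} is a block whose graph is a cycle of length $N$. At each vertex the partition consists of $Q$, $E\setminus gQ$, and ports that partition $B$. The half-edge $E\setminus gQ$ is glued by $g$ to the half-edge $Q$ of the next vertex.

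Suppose that a tiling contains this cycle, and develop a lift of it at the positions $g^j$. Then $\pi$ sends $U\cup\Phi^+$ to one end of the lift, of height $\eps\infty$, where $\eps$ is the sign of the trap. It sends $V\cap\Phi^-$ to the other end. A persistent leaf has no endpoint in the open set $U$. If it had one endpoint in $\Phi^\pm$, it would have both there, with the same image under $\pi$. So both endpoints lie in translates of $B$, and
\begin{equation}\label{eq:ring}
\text{the line of a persistent leaf in $\Theta$ uses fewer than $N$ edges of the lift.}
\end{equation}

For two traps with disjoint cores, we can choose rings with $E\setminus B_2\subset B_1$. At one vertex of the second ring, keep $B_2$ as a single half-edge. At one vertex of the first, partition $B_1$ into $E\setminus B_2$ and cylinders. Gluing $B_2$ to $E\setminus B_2$ by the identity gives a block, which we call a \emph{double ring}. Statement \eqref{eq:ring} holds for both of its cycles.

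\begin{lemma}\label{lem:catch}
There are an integer $R$ and finitely many rings with the following property. Let $(y,x)$ be a leaf and let $a$ be one of its edges in $T_0$. Then there are a port $b$ of one of these rings and $f\in F$ such that $fb$ is the reverse of one of the $R$ edges of the leaf following $a$, and $x\in fU$.
\end{lemma}

\begin{proof}
The condition is open, the set of leaves through $a$ is compact, and there are finitely many $F$-orbits of edges. So it suffices to treat one leaf.

Consider all limits of lines $f_i^{-1}(y,x)$, where $f_i\in F$ tends to $x$. They form a nonempty closed $F$-invariant set of leaves, which contains a minimal such set $\Omega$. The axis of a nontrivial element of $F$ is not a leaf, so $\Omega$ is not a periodic orbit and has no isolated points.

A line of $\Omega$ contains an expanding segment. By Lemma~\ref{lem:trap}, it lies in $V\times U$ for some trap. This open set contains infinitely many lines of $\Omega$, and only finitely many leaves have an endpoint in $\Phi^-$. So some $(y',x')\in\Omega$ has $y'\notin Z$ and $x'\in U$. Choose a ring with $y'\in B$, and let $b$ be a port with $y'\in b^+$. For a suitable sequence $f_i\to x$, we have $f_i^{-1}(y,x)\in b^+\times U$. The leaf then crosses $f_ib$ backwards, and does so after $a$ when $i$ is large.
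\end{proof}

\subsection{Trapping every leaf}

We use the lopsided local lemma for random bijections \cite{ES,HS} in the following form. Take finitely many independent uniform bijections, between pairwise disjoint finite sets. Consider events that each prescribe at most $\ell$ matched pairs. Suppose that, for each element, the events involving it have probabilities summing to at most $1/(8\ell)$. Then with positive probability no event occurs. (Two events are adjacent if they involve a common element. The neighbours of an event thus have probabilities summing to at most $1/4$, which is the usual sufficient condition.)

\begin{prop}\label{prop:random}
Every double ring is contained in a tiling with no persistent leaf.
\end{prop}

\begin{proof}
\emph{A balanced collection.} Start with the double ring, the rings of Lemma~\ref{lem:catch}, and the \emph{plain} block, which has one vertex and whose ports are the edges of $T_0$ leaving $1$.

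Assign to each cylinder its label in the abelianisation $\Z^S$. This is compatible with subdividing $a^+$ into the cylinders of the edges that follow $a$. It therefore extends to an additive function $A\mapsto[A]$ on clopen sets, with $[E]=0$. In a block, the labels of the ports sum to $-\sum[A_e]$, where $e$ runs over the paired half-edges.

For each edge $\{e,\bar e\}$ of the blocks chosen so far, add a block with two vertices and one edge. Its paired half-edges carry $E\setminus A_e$ and $E\setminus A_{\bar e}$, glued by $\gamma_e$. Its ports partition each of $A_e$ and $A_{\bar e}$ into at least two cylinders. In the resulting finite collection, the labels of all ports sum to zero. So the number $q_s$ of ports labelled $s$ equals $q_{s^{-1}}$. Let $q$ be the total number of ports.

\emph{Routes.} A \emph{passage} is an embedded path in a block between two distinct ports. A \emph{route} of length $\ell$ is an initial port, regarded as an exit, followed by $\ell$ passages. Each passage must enter by a port whose label is inverse to that of the previous exit. Gluing and developing, the successive exits become oriented edges $e_0,\dots,e_\ell$ at levels $n_0=0,n_1,\dots,n_\ell$. There are finitely many passages, so consecutive edges are at bounded distance in $\Gamma$.

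A leaf \emph{follows} the route if it runs through all the $e_i$. The route is \emph{bad} if it is followed by a leaf of some type $\eps$ with $\eps n_i\leq0$ for all $i$. Its \emph{weight} is $\prod_{i<\ell}q_{s_i}^{-1}$, where $s_i$ is the label of $e_i$. We claim that the total weight $W(\ell)$ of bad routes of length $\ell$ decays exponentially.

Fix an initial port and a leaf $(y,x)$ through it. At each step, choose the next entry uniformly among the ports with the correct label. Different passages from this entry lead to disjoint subsets of $E$, so the leaf follows at most one. Stop if it follows none. The probability of completing $\ell$ steps is exactly the total weight of the routes from this port that the leaf follows.

From any position, with probability at least $q^{-R-1}$, the next choices are plain blocks followed by the port given by Lemma~\ref{lem:catch}. The process then stops, because $x$ lies in the corresponding translate of $U$. So the total weight for this leaf is at most
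\[(1-q^{-R-1})^{\lfloor\ell/(R+1)\rfloor}.\]
Now choose one leaf for each leaf segment of radius $M(\ell+1)$ about an initial port. By Lemma~\ref{lem:window}, every bad route is followed by a chosen leaf. By Lemma~\ref{lem:leaves}(4), the number of chosen leaves is polynomially bounded in $\ell$. The claim follows. Fix $\ell$ with $16\ell^2W(\ell)<1$.

\emph{Random gluing.} Take $n$ copies of the collection. For each $s\in S$, glue the ports labelled $s$ to those labelled $s^{-1}$ by an independent uniform bijection. We forbid two kinds of events: that given gluings form a cycle of at most $\ell$ blocks, and that given gluings realise a bad route of length $\ell$ on $\ell+1$ distinct blocks.

Fix a port. It is involved in $O(n^{j-1})$ cycles of length $j$, each of probability $O(n^{-j})$. For each bad route of weight $w$, it is involved in at most $2\ell n^\ell$ realisations, each of probability $(1+o(1))wn^{-\ell}$. The sum of these probabilities is at most $2\ell W(\ell)+o(1)$, which is less than $1/(8\ell)$ for large $n$. So some gluing avoids all the events. Take a component containing a double ring.

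Suppose that this tiling has a persistent leaf, of type $\eps$. By \eqref{eq:ring}, its line in $\Theta$ projects to a bi-infinite sequence of passages. Among $2\ell+1$ consecutive gluings that it crosses, choose one whose level, multiplied by $\eps$, is largest. At least $\ell$ of the others lie on one side of it. After reversing the leaf if necessary and translating by $\Gamma$, we obtain a bad route of length $\ell$. Its blocks are distinct, since passages join distinct ports and there is no cycle of length at most $\ell$. This is a forbidden event.
\end{proof}

We can now prove the theorem stated in \cite{HW15}.

\begin{theorem}\label{thm:free}
A hyperbolic group $F\rtimes\Z$, with $F$ free of finite rank, is cubulated.
\end{theorem}

\begin{proof}
We may assume that the rank is at least two. Up to translation, there are finitely many pairs $J_1,J_2$ as in Lemma~\ref{lem:twotraps}, and we take representatives in $T_0$. For each, form a double ring and apply Proposition~\ref{prop:random}. Develop the tiling with the edge joining the two rings at position $1$.

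Proposition~\ref{prop:wall} and Lemma~\ref{lem:qc} give a quasiconvex wall. The ends $\pi(U_1)$ and $\pi(U_2)$ have opposite infinite heights, so this wall cuts every element of $F$ whose axis contains $J_1J_2$.

The dual complex of the translates of these finitely many walls is cocompact. By Lemma~\ref{lem:average}(2), every nontrivial element of $F$ is cut. Cell stabilisers therefore meet $F$ trivially and are cyclic. We conclude by (H2).
\end{proof}

\section{Lifting walls from a Dehn filling}\label{sec:lift}

\subsection{Separating closed sets}

\begin{prop}\label{prop:approx}
Let a cubulated hyperbolic group $\Lambda$ act properly and cocompactly on a connected graph $Y$. Let $Y_0,Y_1$ be nonempty sets of vertices with disjoint closures in $Y\cup\partial\Lambda$. Then there is a quasiconvex wall $u$ with $u=i$ on $Y_i$.
\end{prop}

\begin{proof}
We may assume that $\Lambda$ is torsion-free. Let it act properly and cocompactly on a CAT(0) cube complex $C$, and let $A_i\subset\partial\Lambda$ be the limit set of $Y_i$. We first work in the $1$-skeleton of $C$.

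Any two boundary points are separated by a hyperplane whose limit set contains neither. Indeed, infinitely many hyperplanes cross a geodesic between them, and by uniform local finiteness only finitely many fellow-travel one of its rays. By compactness, there are hyperplanes $\hh_1,\dots,\hh_k$, with associated walls $u_j$, and a Boolean combination $f=\beta(u_1,\dots,u_k)$ that equals $i$ on a neighbourhood of $A_i$. Let $H_j=\Stab(\hh_j)$. We will make $f$ periodic.

\emph{Claim.} For every $R$ there is a finite index normal subgroup $\Lambda'$ with the following property. Whenever hyperplanes $\lambda_m\hh_{j_m}$, with $\lambda_m\in\Lambda'$, all meet one $R$-ball, there is $g\in\Lambda$ with $\lambda_m\hh_{j_m}=g\hh_{j_m}$ for all $m$.

Up to translation, only finitely many configurations $(g_m\hh_{j_m})$ meet an $R$-ball. So it suffices to show that finitely many cosets of quasiconvex subgroups with empty intersection have closures with empty intersection in the profinite completion.

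For two cosets this is (H1). The general case follows by induction from the identity $\overline H\cap\overline{H'}=\overline{H\cap H'}$, whose proof we recall from \cite{Min23}. Let $N\lhd\Lambda$ have finite index, and put $H''=H\cap(H\cap H')N$. A point of $\overline H\cap\overline{H'}$ lies in $h\overline{H''}$ for some $h\in H$. Then $h\in\Lambda\cap\overline{H'}\,\overline{H''}=H'H''$, so $h\in H''$. The point thus lies in $(H\cap H')\overline N$ for every $N$. This proves the claim.

Assume that $f$ is not constant, and fix a vertex $o\in\partial f$. Take $R$ large. Let $u'_j$ be the function that agrees with $u_j$ at $o$ and changes value exactly across the $\Lambda'$-translates of $\hh_j$. Then $f'=\beta(u'_1,\dots,u'_k)$ is invariant under a finite index subgroup $\Lambda''$. By the claim, $f'=f$ on the $R$-ball about $o$. On any other $R$-ball, $f'$ agrees with a translate of some Boolean combination of the $u_j$.

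There are finitely many such combinations. The boundary of each is a finite union of intersections of hyperplane carriers with halfspaces, so it is $\kappa$-quasiconvex for some $\kappa$ independent of $R$. Apply Lemma~\ref{lem:local} to $\partial f'$ with $r=R/2$. The component $Z_0$ containing $o$ gives a wall $u$ that agrees with $f$ on the $(R/2)$-ball about $o$. The stabiliser $H$ of $Z_0$ in $\Lambda''$ acts cocompactly on $Z_0$, so it is quasiconvex. After passing to index two, $H$ preserves the function $u$.

Choose $\rho$, independently of $R$, with the following property: if a vertex $y$ is close enough to $A_i$, then $f=i$ on the ball of radius $\kappa+\kappa'+2$ about the point of $[o,y]$ at distance $\rho$ from $o$. For large $R$, this point is more than $\kappa'$ from $Z_0$. As $o\in Z_0$, the rest of $[o,y]$ misses $Z_0$. Hence $u=i$ near $A_i$, and the limit set of $H$ misses $A_0\cup A_1$. If $f$ is constant, the same holds with $u=f$ and $H=1$.

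Pull $u$ back by an equivariant map $Y^0\to C^0$. It takes the wrong value on a finite set $D\subset Y_0\cup Y_1$, and $HD\cap(Y_0\cup Y_1)$ is finite. By residual finiteness, some finite index subgroup $H'\leq H$ has $H'D\cap(Y_0\cup Y_1)=D$. Add the characteristic function of $H'D$ to $u$.
\end{proof}

\subsection{Lifting convex hulls}

Let $(\Gamma,\scrP)$ be relatively hyperbolic, with cusped space $X$. We call a constant \emph{uniform} if it is independent of the long filling and of all choices made in the quotient.

Consider a filling with $\bar\Gamma$ hyperbolic, a quasiconvex subgroup $\bar H\leq\bar\Gamma$, and a set $\bar S\subset\bar X^0$ consisting of finitely many $\bar H$-orbits. Let $\bar N$ be the union of all geodesics of $\bar X$ with endpoints in $\bar S$. It is $2\delta$-quasiconvex. Since undistorted subgroups are relatively quasiconvex \cite{Hru}, it has finitely many $\bar H$-orbits of vertices at each depth.

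For $D>\delta$, let $\bar Z$ be the union of $\bar N$ and the $D$-horoballs that it meets. These horoballs are convex, so $\bar Z$ is $\kappa$-quasiconvex, with $\kappa$ depending only on $\delta$. Let $N,Z\subset X$ be the preimages of $\bar N,\bar Z$, and let $r_0,\kappa'$ be given by Lemma~\ref{lem:local}.

\begin{lemma}\label{lem:hull}
Fix $D>\delta$ and $r\geq r_0$. For long fillings, $Z$ satisfies the hypothesis of Lemma~\ref{lem:local}. Let $Z_0$ be a component of $\calN_\kappa(Z)$, and let $H_0$ be its stabiliser in the preimage of $\bar H$.
\begin{enumerate}
\item $H_0$ has finitely many orbits of vertices at each depth in $N\cap Z_0$. If all $P/N_P$ are finite, the same holds in $Z_0$.
\item If $Z_0$ reaches depth $D+\kappa$ over a peripheral coset, or is preserved by an infinite subgroup of the stabiliser of that coset, then it contains the $D$-horoball over the coset.
\end{enumerate}
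\end{lemma}

\begin{proof}
Take a geodesic of length at most $r$ with endpoints in $Z$. If it starts at depth at least $D+r$, it lies in a $D$-horoball contained in $Z$. Otherwise it projects to a geodesic, by (F2). Since distances to $Z$ equal the corresponding distances to $\bar Z$, it lies in $\calN_\kappa(Z)$.

For (1), the preimage of $\bar H$ has the stated finiteness properties on $N$ and $\calN_\kappa(Z)$, and an element carrying a vertex of $Z_0$ into $Z_0$ preserves $Z_0$. The first case of (2) follows from the definition of $Z$. In the second case, geodesics between points of an orbit go arbitrarily deep into the horoball, and $Z_0$ is quasiconvex.
\end{proof}

\subsection{Cutting geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We will choose uniform constants $D,r,L$, and then take a long cubulated filling with all $P/N_P$ finite. Let $\sigma\colon[-L,L]\to X$ be one of the finitely many geodesics with $\sigma(0)=1$. By (F2), its image $\bar\sigma$ is a geodesic. Let $p\colon\bar X^0\to[-L,L]$ record a nearest point of $\bar\sigma$. There is $c=c(\delta)$ such that $p$ changes by at most $c$ along an edge, and such that a geodesic whose endpoints have projections more than $c$ apart passes within $c$ of every point of $\bar\sigma$ between these projections.

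\emph{The wall associated with $\sigma$.} Let $Y$ be the part of $\bar X$ of depth at most $D'$. Here $D'>D+L$ is so large that the vertices of depth $D'$ over each coset are pairwise adjacent. Then $Y$ is isometrically embedded and $\bar\Gamma$-cocompact. The subsets $\{p\leq-c\}$ and $\{p\geq c\}$ of $Y$ have disjoint closures, so Proposition~\ref{prop:approx} separates them by a quasiconvex wall $\bar u$.

Let $\bar H$ be the stabiliser of $\bar u$, and let $\bar S$ be the vertex set of $\partial\bar u$. Extend $\bar u$ to $\bar X$ by making it constant on vertical rays below depth $D'$. We still have $\partial\bar u\subset\bar Z$.

We have $|p|\leq2c$ on $\bar S$, so $|p|$ is bounded in terms of $\delta$ on $\bar N$. A $D$-horoball is convex and at distance at least $D$ from $\bar\sigma(0)$. Fix $D$ large in terms of $\delta$. Then $|p|$ is also uniformly bounded on the $D$-horoballs that meet $\bar N$. Hence $|p|\leq c'$ on $\calN_\kappa(\bar Z)$, with $c'$ depending only on $\delta$. It follows that
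\[d\bigl(\sigma(s),\calN_\kappa(Z)\bigr)\geq(|s|-c')/2.\]
Fix $r>\max(r_0,2c')$ and $L>c+c'+2(\kappa'+2\delta)$.

The pullback of $\bar u$ changes value on an odd number of edges of $\sigma$. These edges lie within $2c'$ of each other, hence in one component $Z_0$. Lemma~\ref{lem:local} gives a wall $u_0$ of $X$, with carrier $Z_0$, that separates the endpoints of $\sigma$. These endpoints are more than $\kappa'+2\delta$ from $Z_0$. So a geodesic line containing $\sigma$ meets $Z_0$ only in $\sigma$, and its endpoints are not limit points of $Z_0$. Thus $u_0$ cuts every loxodromic element whose fixed points are joined by such a line.

Take all translates of the pairs $(u_0,Z_0)$, for all $\sigma$. By Lemma~\ref{lem:hull}(1), each vertex of $X$ lies in the carrier of only finitely many pairs. Let $C$ be the dual cube complex. Every geodesic line of $X$ has a vertex of depth zero, so every loxodromic element is cut.

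\emph{Cocompactness.} The carriers of finitely many pairwise crossing walls intersect pairwise, so they come uniformly close to one vertex. If this vertex is very deep, then they all contain one $D$-horoball, by Lemma~\ref{lem:hull}(2). In either case they come uniformly close to a vertex of bounded depth. There are finitely many orbits of such families.

\emph{Peripheral subgroups.} Let $x$ be a vertex of depth $D+\kappa$ over $P\in\scrP$. A wall separating two points of $Px$ crosses a horizontal path at this depth, so its carrier contains the $D$-horoball over $P$. Only finitely many walls have such a carrier. Hence the image $\hat x$ of $x$ in $C$ has finite $P$-orbit, and $P$ fixes a point.

\emph{Stabilisers.} Let $Q$ be an infinite cube stabiliser. It has no loxodromic element, so after conjugation it lies in some $P\in\scrP$. Let $v$ be a vertex of the cube. A finite index subgroup of $Q$ fixes $v$ and $\hat x$, and preserves each of the finitely many walls between them, together with a carrier. By Lemma~\ref{lem:hull}(2), these carriers contain the $D$-horoball over $P$. These walls therefore have finite $P$-orbits, and so does $v$. Thus $Q$ has finite index in $P$.
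\end{proof}

\section{Cutting peripheral subgroups}\label{sec:upgrade}

In this section we prove Theorem~\ref{thm:upgrade}. Let $(\Gamma,\scrP)$ be as in its statement. The peripheral subgroups are residually finite, so (F3) gives arbitrarily long cubulated hyperbolic fillings in which each $N_P$ is special and of finite index in $P$. Replace $\Gamma$ by the preimage of a torsion-free normal subgroup of finite index in one of them. We may thus assume that each $P$ acts freely on a CAT(0) cube complex $C_P$ with compact special quotient.

A subgroup of $P$ is \emph{convex} if it acts cocompactly on a convex subcomplex of $C_P$. This subcomplex can be chosen to contain any given compact set, and convexity is a commensurability invariant. Call a wall $u$ in the Cayley graph of $\Gamma$ \emph{admissible} if it is preserved by a relatively quasiconvex subgroup $H$, cocompact on $\partial u$, such that all intersections $gHg^{-1}\cap P$ are convex. Such an $H$ is finitely generated and has finite index in the stabiliser of $u$.

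For a peripheral coset $\Pi$, let $\pr_\Pi\colon\Gamma\to\Pi$ be a nearest point projection for the metric of $X$. Distances between points of $\Pi$ are measured in its word metric. Thin triangles and the convexity of horoballs give a uniform constant $c$ such that the following hold, both in $X$ and in $\bar X$.
\begin{enumerate}
\item[(P1)] Two adjacent vertices, or two vertices of one peripheral coset other than $\Pi$, have projections at most $c$ apart.
\item[(P2)] If the projections of $x,y$ are more than $c$ apart, then a geodesic $[x,y]$ passes within $c$ of both.
\item[(P3)] A vertex of $\Pi$ on $[x,y]$ is within $c$ of $\pr_\Pi(x)$ or $\pr_\Pi(y)$. For a vertex of $\Pi$ within distance $\mu$ of $[x,y]$, the same holds with a uniform constant depending on $\mu$.
\end{enumerate}

\begin{lemma}\label{lem:cocompact}
Finitely many orbits of admissible walls give a cocompact dual complex.
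\end{lemma}

\begin{proof}
Choose cocompact carriers equivariantly. Let $Z_i$ be the carriers of finitely many pairwise crossing walls. It suffices to show that they come boundedly close to one vertex.

The hull of $Z_i$ in $X$ is $2\delta$-quasiconvex, so the hulls come boundedly close to one vertex. If it has bounded depth, we conclude by relative quasiconvexity. Otherwise all the hulls enter the horoball over one coset, which we may take to be $P$. Then each $Z_i$ comes boundedly close to $P$, and there are finitely many $P$-orbits of such walls.

By (P2) and relative quasiconvexity, $\pr_P(Z_i)$ lies boundedly close to $Z_i$. It is therefore at bounded Hausdorff distance from an orbit of the convex subgroup of $P$ that stabilises the wall. So its image in $C_P$ is contained in a convex subcomplex at bounded Hausdorff distance from it. These subcomplexes intersect pairwise, hence they have a common vertex. A point of $P$ near this vertex is boundedly close to all the $Z_i$.
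\end{proof}

\begin{prop}\label{prop:extend}
Let $\hh$ be a hyperplane of $C_P$ that induces a wall $f\colon P\to\Z/2$ through an orbit map. Then $f$ extends to an admissible wall of $\Gamma$.
\end{prop}

\begin{proof}
\emph{The filling.} The translates of $\hh$ are disjoint, so they are dual to a $P$-tree $T$. Take a deep finite index normal subgroup $P_0\lhd P$. Let $N_P$ be generated by the intersections of $P_0$ with the vertex stabilisers of $T$. Then $\bar T=N_P\backslash T$ is a tree, on which $\bar P=P/N_P$ acts cocompactly with finite stabilisers. Thus $\bar P$ is virtually free. Fill the other peripheral subgroups along deep finite index subgroups.

This filling is as long as we wish. By (F1), (F3) and (H2), $\bar\Gamma$ is hyperbolic and cubulated. The group $\Stab(\hh)$ is finitely generated and acts cocompactly on $\partial f$. It is separable in $P$ \cite{HaW}, so we may also assume that the copies of $\partial f$ given by distinct $N_P$-translates of $\hh$ are as far apart as we wish.

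\emph{The wall in the quotient.} The image of $\hh$ in $\bar T$ defines a wall $\bar f$ of $\bar P$, with $\partial\bar f$ finite. Its pullback to $P$ has boundary $N_P\partial f$. Let $Y_i\subset\bar\Gamma$ consist of $\bar f^{-1}(i)$ and of all elements whose projection to $\bar P$ lies in $\bar f^{-1}(i)$ at distance more than $c$ from $\partial\bar f$.

Outside a finite set, points of $Y_0$ and $Y_1$ have projections more than $c$ apart. A Cayley graph geodesic passes boundedly close to the depth zero vertices of a cusped space geodesic with the same endpoints \cite{Hru}. By (P2), a Cayley graph geodesic between our two points therefore passes near both projections. Since $\bar P$ is quasiconvex, it also passes near the finite set $\partial\bar f$. Hence $Y_0$ and $Y_1$ have disjoint closures.

Proposition~\ref{prop:approx} gives a quasiconvex wall $\bar u$ of the Cayley graph that extends $\bar f$. By (P1), $\partial\bar u$ projects within $2c$ of $\partial\bar f$. Let $\bar H$ be a torsion-free finite index subgroup of its stabiliser. The group $\bar H\cap\bar P$ preserves $\partial\bar f$, so it is trivial.

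\emph{Lifting.} The group $\Gamma$ is finitely presented, as its peripheral subgroups are. Let $\mu$ exceed $\kappa+\kappa'$ and the lengths of the relators. Put $\mu'=\mu+c+2\delta+\kappa+\kappa'$ and take $D>\mu'$. Take $r>\max(r_0,\mu)$ so large that $\partial f$ is connected by steps of length at most $r$. These constants are uniform.

Apply Lemma~\ref{lem:hull}, with $\bar S$ the vertex set of $\partial\bar u$, and let $Z_0$ be the component containing $\partial f$. Let $\Sigma$ be the part of the preimage of $\partial\bar u$ that lies in $Z_0$. The parabolic subgroups of $H_0$ need not be convex, so we will keep only part of $\Sigma$.

Let $\Omega$ be the set of elements of $\Gamma$ within distance $\mu$ of $N\cap Z_0$ in $X$. For a peripheral coset $\Pi$ meeting $\Omega$, let $\Omega_\Pi$ be the set of points of $\Pi$ within distance $\mu'$ of $N\cap Z_0$. The group $H_0$ is cocompact on $\Omega$, and the stabiliser $H_\Pi$ of $\Pi$ in $H_0$ is cocompact on $\Omega_\Pi$. The quasiconvexity of $Z_0$ and the choice of $D$ give the following, where (b) uses (P2) for geodesics starting in $\Omega\cap\Pi$.
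\begin{enumerate}
\item[(a)] The depth zero vertices of geodesics of $X$ between vertices of $\Sigma$ lie in $\Omega$.
\item[(b)] If $\Pi$ meets $\Omega$, then $\pr_\Pi(\Omega)\subset\Omega_\Pi$.
\end{enumerate}

\emph{Cells.} We partition the sets $\Omega_\Pi$ into \emph{cells}, $H_0$-equivariantly, so that points at distance at most $c$ lie in one cell and the stabiliser in $H_\Pi$ of each cell is convex. If $H_\Pi$ is infinite, then by Lemma~\ref{lem:hull}(2) it is the full preimage, in $\Stab(\Pi)$, of the intersection of $\bar H$ with the corresponding peripheral quotient. There are three cases.
\begin{itemize}
\item Suppose that $\Pi=P$, up to translation by $H_0$. By (P3), $\Omega_P$ is uniformly close to $N_P\partial f$. Take one cell near each of the widely separated copies of $\partial f$. The group $H_P$ is trivial or equal to $N_P$, so cell stabilisers are trivial or of finite index in a hyperplane stabiliser.
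\item Otherwise, if $H_\Pi$ is trivial or the peripheral quotient is finite, take a single cell.
\item In the remaining case, translate $\Pi$ to $P$ to simplify notation. The image of $H_\Pi$ in $\bar P$ is an intersection of quasiconvex subgroups, so it is finitely generated. It thus acts cocompactly on a subtree of $\bar T$ containing a large neighbourhood of the image of $\Omega_\Pi$. The components of the preimage of this subtree in $T$ define the cells. The stabiliser of a component acts cocompactly on it, and contains a finite index subgroup of the $P$-stabiliser of each of its vertices. So it acts cocompactly on the corresponding convex subcomplex of $C_P$.
\end{itemize}

\emph{The admissible wall.} Consider the equivalence relation on $\Omega$ generated by adjacency in the Cayley graph and by lying in a common cell. Let $\Omega'$ be the class containing the vertices of $\partial f$. Its stabiliser $H$ in $H_0$ acts cocompactly on it. By (b) and (P1):
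\begin{enumerate}
\item[(c)] If $\Pi$ meets $\Omega'$, then $\pr_\Pi(\Omega')$ lies in one cell.
\end{enumerate}
Let $\Sigma'$ be the union of the edges of $\Sigma$ with endpoints in $\Omega'$. A relator through an edge of $\Sigma'$ has all its vertices in $\Omega'$. As $r>\mu$, it meets the preimage of $\partial\bar u$ only in $\Sigma'$. Hence $\Sigma'=\partial u$ for a wall $u$. By (c), the edges of $\Sigma'$ in the Cayley graph of $P$ are those of $\partial f$, so $u$ extends $f$.

Let $[x,y]$ be a geodesic of $X$ between vertices of $\Sigma'$. By (a), its depth zero vertices lie in $\Omega$. Two successive ones are adjacent or lie in a common coset $\Pi$. In the latter case, if the first lies in $\Omega'$, then (P3) and (c) put them in the same cell. By induction they all lie in $\Omega'$, so $H$ is relatively quasiconvex.

Finally, suppose that $H\cap\Stab(\Pi)$ is infinite. Then some such geodesic meets $\Pi$, so $\Pi$ meets $\Omega'$. By (c), $H\cap\Stab(\Pi)$ is the stabiliser in $H_\Pi$ of a cell, and is convex.
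\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upgrade}]
By (F3), the construction in the proof of Theorem~\ref{thm:lift} applies to $\Gamma$. The stabilisers of its walls are relatively quasiconvex, and meet each peripheral conjugate in a finite or finite index subgroup, by Lemma~\ref{lem:hull}. The nonconstant restrictions of these walls to $\Gamma$ are thus admissible, and they cut all loxodromic elements.

Add the translates of the walls of Proposition~\ref{prop:extend}, for finitely many hyperplanes representing all orbits of induced walls in each $P$. Every nontrivial element of $P$ is cut by a hyperplane crossing its axis in $C_P$, since the translates of that hyperplane are disjoint. By Lemma~\ref{lem:cocompact}, the dual complex is cocompact. Its cell stabilisers contain no loxodromic and no nontrivial parabolic element, so they are finite. Thus $\Gamma$ is cubulated.

Hyperplane stabilisers meet each $P$ in convex subgroups. These subgroups and their pairwise products are separable in $P$ \cite[Theorem A.1]{Rey}. A proper cocompact cubulation of a relatively hyperbolic group with these separability properties is virtually special \cite[Theorem 1.2]{Rey}, \cite[Theorem A]{GM22}.
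\end{proof}

\section{Filling the mapping torus}\label{sec:torus}

Let $G$, $\calA$ and $\Gamma$ be as in Theorem~\ref{thm:main}. Each $A\in\calA$ is finitely generated. Let $A(n)$ be the intersection of its subgroups of index at most $n$. The subgroups $A(n)$ are characteristic, of finite index, and decrease to the trivial group. Let $K_n$ be the normal closure in $G$ of all the $A(n)$. It is $\phi$-invariant, so
\[\Gamma_n=\Gamma/K_n=G_n\rtimes\Z,\qquad\text{where }G_n=G/K_n.\]
Here $G_n$ is a filling of $G$ with finite peripheral quotients, and $\Gamma_n$ is a filling of $\Gamma$ with virtually cyclic peripheral quotients. By (F1), both are hyperbolic for large $n$.

\begin{lemma}\label{lem:reduce}
If $\Gamma_n$ is cubulated for all large $n$, then $\Gamma$ is relatively cubulated.
\end{lemma}

\begin{proof}
Let $B$ be given by Theorem~\ref{thm:lift}, and take $n$ so large that the $A(n)$ avoid $B$. By (H3), filling $\Gamma_n$ along deep finite index subgroups of its virtually cyclic peripheral subgroups gives a cubulated group. The composite is a filling of $\Gamma$ along finite index subgroups, which we may choose to avoid $B$.
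\end{proof}

The next statement is the main theorem of \cite{DKM}. We use their induction, with Theorem~\ref{thm:free} and Lemma~\ref{lem:reduce} in place of the cubulation of \cite{DK}.

\begin{prop}\label{prop:hyp}
If $G$ and $\Gamma=G\rtimes_\phi\Z$ are hyperbolic, then $\Gamma$ is cubulated.
\end{prop}

\begin{proof}
By (H1), we may pass to finite index subgroups. If $G$ is virtually free, Theorem~\ref{thm:free} applies. In general, by \cite[Proposition 5.2]{DKM}, we may assume that $G$ is a free product of closed surface groups and infinite cyclic groups. We induct on the number of factors. If $G$ is a surface group, then $\Gamma$ is a closed hyperbolic $3$-manifold group, and is cubulated by \cite{KM,BW}.

Suppose that $G$ is neither free nor a surface group. After taking a power, $\phi$ preserves a maximal periodic proper free factor system, given by $G=B_1*\dots*B_l*F_r$. The proof of \cite[Theorem 4.2]{DKM} establishes two facts without using any cubulation. First, the suspensions of the $B_i$ are quasiconvex, so by induction they are cubulated. Second, if $l+r=2$, then after taking a further power, $\Gamma$ splits over a cyclic group with these suspensions as vertex groups. In that case we conclude by (H2).

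If $l+r\geq3$, then $\phi$ is atoroidal and has no twinned subgroups \cite[Lemmas 3.1 and 3.3]{DKM}. So $\Gamma$ is hyperbolic relative to the suspensions of the $B_i$ \cite{DL}. For $\calA=\{B_1,\dots,B_l\}$, the groups $G_n$ are virtually free, so the $\Gamma_n$ are cubulated. By Lemma~\ref{lem:reduce}, $\Gamma$ is relatively cubulated, and we again conclude by (H2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:hyp}, $\Gamma_n$ is cubulated for large $n$. Apply Lemma~\ref{lem:reduce}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1), let $\calA$ represent the $G$-conjugacy classes of intersections of $G$ with maximal parabolic subgroups of $\Gamma$. This is a finite almost malnormal family, and its members are residually finite because $G$ is. Being finitely generated subgroups of a free product, they are quasiconvex relative to the factors. Each infinite $H_i$ is conjugate into one of them. Hence $G$ is hyperbolic relative to $\calA$ \cite[Theorem 1.1]{Yan}.

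In (2), the maximal polynomially growing subgroups form a finite malnormal family of quasiconvex subgroups, and $\Gamma$ is hyperbolic relative to their suspensions \cite[Theorems 1.1 and 1.2]{DK2}. In both cases Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
If the suspensions are virtually special, apply Theorems~\ref{thm:main} and~\ref{thm:upgrade}. Conversely, a peripheral subgroup of a cubulated relatively hyperbolic group acts cocompactly on a convex subcomplex \cite{SW}, so it inherits virtual specialness.

Suppose that $\Gamma=F\rtimes_\phi\Z$ is hyperbolic relative to virtually abelian subgroups. Polynomially growing elements are parabolic in every relatively hyperbolic structure on $\Gamma$ \cite[\S1.4]{DK2}. The maximal polynomially growing subgroups are therefore cyclic, and their suspensions are virtually $\Z^2$. So $\Gamma$ is virtually special. If a special subgroup of index $m$ acts properly and cocompactly on $C$, then $\Gamma$ acts properly on $C^m$. This action is free because $\Gamma$ is torsion-free.
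\end{proof}

\end{document}
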